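\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Hs}{(\mathcal{H}_s)}
\newcommand{\Hc}{(\mathcal{H}_c)}
\newcommand{\pf}{\noindent{\bf Proof:}\ }
\newcommand{\epf}{\ $\diamond$\par\medskip}
\begin{document}
\title[A planar scalar field equation]
{On the Positive Solutions of a Planar Scalar Field Equation:
Global Branch, Uniqueness and Convergence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We consider the Dirichlet problem for $-\Delta u+\lambda u=u^p$ in a
convex planar domain, for arbitrary $p>1$ and $\lambda>0$. If the
domain has two axes of symmetry, we prove that the positive solution
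is unique and nondegenerate. The boundary need not be smooth, and the
infinite strip is included, up to translations. Without symmetry, for
smooth and positively curved domains, we prove that exactly one
solution is power concave, and that these solutions form a global
branch with no turning or bifurcation points. The main tool is a
Picone identity for the second eigenvalue of a degenerate elliptic
operator. As an application, we identify the limits of the bounded
nonnegative solutions of the parabolic equation.
\end{abstract}
\maketitle

\section{Introduction}
Equations in which a linear loss competes with a superlinear source
describe self-trapped beams in waveguides, standing waves of confined
attractive condensates \cite{sulem}, and threshold states of
reaction-diffusion processes. The profile of such a state solves
\begin{equation}\label{P}
-\Delta u+\lambda u=u^p,\quad u>0\quad\mbox{in }\Omega,\qquad
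u\in H^1_0(\Omega),
\end{equation}
and is an equilibrium of the parabolic problem
\begin{equation}\label{par}
\partial_t\phi-\Delta\phi+\lambda\phi=\phi^p\quad\mbox{in }
\Omega\times(0,\infty),\qquad \phi|_{\partial\Omega}=0.
\end{equation}
In this work $\Omega\subset\R^2$ and $p>1$.

It is a long-standing conjecture that (\ref{P}) has at most one
solution in a bounded convex domain; see \cite{gnn,dan88,dgp,mppr}.
For $\lambda=0$ the planar problem is now understood. Dancer
\cite{dan88} proved uniqueness in domains which are symmetric and
convex in two orthogonal directions, and Damascelli, Grossi and
Pacella \cite{dgp} gave a proof through nondegeneracy. Lin \cite{lin}
treated least energy solutions in convex domains. Very recently,
Chen, Luo, Peng, Zhong and Zhou \cite{clpzz} and Bartolucci,
Cosentino, Dutta and Thizy \cite{bcdt} obtained uniqueness among all
positive solutions, in smooth and in arbitrary bounded convex domains
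respectively.

For $\lambda\neq0$ the equation loses its scaling invariance, and much
less is known. The disc is covered by Kwong's theorem \cite{kwong}.
For other domains, the results known to us are perturbative or generic
(see \cite{dan03}), or computer assisted: McKenna, Pacella, Plum and
Roth \cite{mppr,mppr2} treat the square, with $\lambda\leq0$ and
$p=2,3$. To our knowledge, for general $\lambda>0$ uniqueness has been
open even in a square, an ellipse or a strip. In the strip,
nondegeneracy has had to be assumed in gluing constructions such as
\cite{acp}.

We shall work under one of the following assumptions.\vspace{.2cm}

\noindent
$\Hs$\ \ $\Omega\neq\R^2$ is a convex domain, symmetric about two
distinct lines through the origin.\vspace{.2cm}

\noindent
$\Hc$\ \ $\Omega$ is a bounded convex domain, whose boundary is of
class $C^\infty$ and has positive curvature.\vspace{.2cm}

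A domain satisfying $\Hs$ is either bounded or a strip. Rectangles,
rhombi, ellipses and all regular polygons are examples. We write
$L=-\Delta+\lambda-pu^{p-1}$ for the linearized operator on
$H^1_0(\Omega)$. Our main result settles the question in this class of
domains for every $\lambda>0$.

\begin{theorem}\label{main1}
Assume $\Hs$, and let $p>1$ and $\lambda>0$.

(i) If $\Omega$ is bounded, then (\ref{P}) has exactly one solution.
It has Morse index one, and $\ker L=\{0\}$.

(ii) If $\Omega=\R\times(-l,l)$, then (\ref{P}) has exactly one
solution $u$ up to translations in $x_1$. It has Morse index one, and
$\ker L$ is spanned by $\partial_{x_1}u$.
\end{theorem}

The spectral part of the proof, given in Section 3, uses no symmetry.
We call a solution \emph{power concave} if the Hessian of
$u^{-(p-1)/2}$ is positive definite throughout $\Omega$. The existence
of a solution with $u^{-(p-1)/2}$ convex is due to Gallo, Mosconi and
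Squassina \cite{gms}. The uniqueness and nondegeneracy in the next
theorem are new.

\begin{theorem}\label{main2}
Assume $\Hc$ and let $p>1$. For every $\lambda>0$, problem (\ref{P})
has exactly one power concave solution $u_\lambda$. It has Morse index
one, and $\ker L=\{0\}$. The branch
$\{(\lambda,u_\lambda):\lambda>0\}$ is a $C^1$ curve, and it is a
connected component of the set of all solutions with $\lambda>0$.
\end{theorem}

Our use of approximating domains is in the spirit of Karachalios and Zographopoulos
\cite{kz}. They study an equation with absorption, whose diffusion
coefficient vanishes at isolated points. They remove these points from
the domain, control the principal eigenvalue by Picone's identity, and
pass a global branch from approximating domains to the given one,
which may be unbounded. Problem (\ref{P}) conceals a degeneracy of the
same kind: the substitution $\varphi=|\nabla u|z$ turns $L$ into an
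operator with diffusion coefficient $|\nabla u|^2$, which vanishes at
the maximum point of $u$.

The new difficulty is that our solutions are unstable, so that
\emph{the eigenvalue to be controlled is the second one}. On the
punctured domain we use as coordinates the direction $\theta$ of
$-\nabla u$ and Payne's function $\tau$ (see \cite{sperb}), as in the
hodograph method of gas dynamics. The quadratic form of $L$ becomes
\[
\iint\big(|\nabla u|^4z_\tau^2+z_\theta^2-z^2\big)\,d\theta\,d\tau .
\]
Up to sign, the last two terms are Minkowski's mixed area form, which
has exactly one positive direction. We prove a Picone identity in
which \emph{the positive supersolution is replaced by a family of
convex sets}. This step is inspired by Hilbert's spectral formulation
of Minkowski's inequality; see \cite{schneider,svh}. The convex sets
are built from the stress tensor of $u$ and from the one-dimensional
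solutions of the equation. As in \cite{kwong}, a free parameter is
tuned to the solution in order to make up for the lack of scaling.

In Section 4 we show that in a symmetric domain every solution lies on
one global branch, along which power concavity persists. The
parametrization of this branch by the amplitude, and the nodal
argument behind it, follow Holzmann and Kielh\"ofer \cite{hk} and
\cite{dgp}. The persistence of concavity is the continuity method of
Caffarelli and Friedman \cite{cf}, used for this equation in
\cite{gms}. Corners and strips are then reached by approximation.
Section 5 contains the following consequence, and a remark on what
remains open.

\begin{corollary}\label{conv}
Let $\Omega$ be bounded and satisfy $\Hs$, and let $p>1$,
$\lambda>0$. As $t\to\infty$, every bounded nonnegative solution of
(\ref{par}) converges in $H^1_0(\Omega)$ either to zero or to the
unique solution of (\ref{P}).
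\end{corollary}

\section{Preliminaries}
{\bf Notation and basic facts.}\ \ We set
\[
f(s)=s^p-\lambda s,\quad F(s)=\frac{s^{p+1}}{p+1}-\frac{\lambda s^2}{2},
\quad m=\frac{p+1}{2},\quad c_0=\frac{\lambda(p-1)}{2(p+1)} .
\]
Given a solution $u$, we let
$Q(\varphi)=\int_\Omega(|\nabla\varphi|^2-f'(u)\varphi^2)\,dx$. The
equation gives
\begin{equation}\label{Lid}
Lu=-(p-1)u^p,\qquad L(x\cdot\nabla u)=2f(u),\qquad
L(e\cdot\nabla u)=0\quad(e\in\R^2).
\end{equation}
In particular $Q(u)<0$. The term $pu^{p-1}$ is a compact perturbation,
so the subspaces on which $Q\leq0$ have bounded dimension.

In a bounded domain or a strip, a solution is obtained by the usual
constrained minimization. Solutions, and elements of $\ker L$, are
analytic in $\Omega$. Since $\Omega$ is convex, they belong to
$H^2(\Omega)\cap C(\overline\Omega)$ \cite{grisvard}. In a strip they
decay exponentially, together with their gradients. Almost every point
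of a convex boundary has an interior tangent disc, so Hopf's lemma
applies at almost every boundary point. Under $\Hc$, solutions belong
to $C^{2,\alpha}(\overline\Omega)$. When we use the implicit function
theorem we write $u_+^p$ for $u^p$, so that nonzero solutions are
positive.

Picone's identity will be used in the following form. If $h>0$ is
smooth in an open set $D\subset\Omega$ and $\varphi\in C_c^\infty(D)$,
then
\begin{equation}\label{PI}
Q(\varphi)=\int_D h^2\Big|\nabla\frac{\varphi}{h}\Big|^2dx
+\int_D\frac{Lh}{h}\,\varphi^2\,dx .
\end{equation}
Suppose that $Lh=0$ and $D$ is connected. By density and Fatou's
lemma, $Q\geq0$ on $H^1_0(D)$, and equality can hold only for
multiples of $h$.

We recall three known theorems.

\begin{theorem}[\cite{gnn,bn91,bn90}]\label{sym}
Let $\Omega$ be bounded, convex and symmetric about the line
$x\cdot e=0$, and let $\lambda\geq0$. Every solution of (\ref{P}) is
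symmetric about this line, and $e\cdot\nabla u<0$ where $x\cdot e>0$.
In $\R\times(-l,l)$ the same holds for both coordinate axes, after a
translation in $x_1$.
\end{theorem}

\begin{theorem}[\cite{gnn,gnn2,kwong}]\label{kw}
For $\lambda>0$, problem (\ref{P}) has exactly one solution in a disc.
Up to translations, $-\Delta U+U=U^p$ has exactly one positive
solution $U_*$ in $\R^2$ which tends to zero at infinity.
\end{theorem}

\begin{theorem}[\cite{cf,kl}]\label{rank}
Let $v$ be a smooth convex solution of $\Delta v=B(v,\nabla v)>0$ in a
domain. Suppose that $B$ is smooth and that
$\partial_v^2(1/B)\geq0$ wherever $B>0$. Then $D^2v$ has constant
rank.
\end{theorem}

A domain satisfying $\Hc$ is joined to the unit disc $B_1$ by the
domains $\Omega_s=(1-s)B_1+s\Omega$, $0\leq s\leq1$. They satisfy
$\Hc$ and have every axis of symmetry of $\Omega$ through the origin.
We identify their function spaces by smooth diffeomorphisms which
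respect these symmetries. The a priori estimate of Gidas and Spruck
\cite{gs}, the lower bound
$\|u\|_\infty^{p-1}\geq\lambda_1(\Omega_s)$ and Schauder theory
give:\vspace{.2cm}

\noindent
$(\mathcal{C})$\ \ The solutions on $\Omega_s$, with $s\in[0,1]$ and
$\lambda$ in a compact subset of $[0,\infty)$, form a compact set in
$C^{2,\alpha}$.\vspace{.2cm}

\noindent
Here and below $0<\alpha<\min\{1,p-1\}$. Finally, the Hessian of
$v=u^{-(p-1)/2}$ is a positive multiple of the matrix
\[
\mathbf{H}=m\,\nabla u\otimes\nabla u-uD^2u .
\]
Thus $u$ is power concave if and only if $\mathbf{H}>0$ in $\Omega$.

\section{The Second Eigenvalue of the Linearized Problem}
In this section we assume $\Hc$, and $u$ is a power concave solution.
Its only critical point is its maximum point $x_0$. We put $M=u(x_0)$
and $\tau_0=F(M)$.\vspace{.2cm}

{\bf A. Coordinates on the punctured domain.}\ \ In this part
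$\lambda\geq0$. Away from $x_0$ we define
\[
\rho=|\nabla u|,\qquad \tau=\frac{\rho^2}{2}+F(u),\qquad
n=-\frac{\nabla u}{\rho}=(\cos\theta,\sin\theta),\qquad
t=(-\sin\theta,\cos\theta),
\]
and $k=-D^2u(t,t)$, $b=D^2u(n,t)$, $N=k^2+b^2$. We also set
\begin{equation}\label{d}
d=\operatorname{tr}\mathbf{H}=m\rho^2+uf(u)=(p+1)(\tau+c_0u^2).
\end{equation}
The equation gives $D^2u(n,n)=k-f(u)$. Hence, in the frame $(n,t)$,
\begin{equation}\label{frame}
\mathbf{H}=\begin{pmatrix}d-uk&-ub\\-ub&uk\end{pmatrix},\qquad
\rho\nabla\theta=kt-bn,\qquad \nabla\tau=-\rho(kn+bt).
\end{equation}
Power concavity implies
\begin{equation}\label{conc}
k>0,\qquad d>0,\qquad \frac kN>\frac ud .
\end{equation}
So $\nabla\theta$ and $\nabla\tau$ are nonzero and orthogonal, and
$\rho^2\nabla\theta$ is the rotation of $\nabla\tau$ by a fixed right
angle. In particular $\operatorname{div}(\rho^2\nabla\theta)=0$.

Let $x_b(\theta)$ be the boundary point with outer normal
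$(\cos\theta,\sin\theta)$, and let
$\tau_b(\theta)=\frac12|\nabla u(x_b(\theta))|^2>0$.

\begin{lemma}\label{coord}
The map $(\theta,\tau)$ is a diffeomorphism of
$\Omega\setminus\{x_0\}$ onto
\[
\mathcal{O}=\{(\theta,\tau):\ \theta\in\R/2\pi\mathbb{Z},\
\tau_b(\theta)<\tau<\tau_0\}.
\]
In these coordinates
\begin{equation}\label{der}
u_\tau=\frac kN,\qquad n\cdot dx=-\frac{du}{\rho},\qquad
t\cdot x_\theta=\rho u_\tau .
\end{equation}
If $\varphi=\rho z\in C_c^\infty(\Omega\setminus\{x_0\})$, then
\begin{equation}\label{Qhod}
Q(\varphi)=\iint_{\mathcal O}
\big(\rho^4z_\tau^2+z_\theta^2-z^2\big)\,d\theta\,d\tau .
\end{equation}
\end{lemma}
\pf By (\ref{frame}) the map is a local diffeomorphism, with
\[
x_\tau=-\frac{kn+bt}{\rho N},\qquad x_\theta=\frac{\rho(kt-bn)}{N}.
\]
This gives (\ref{der}). The function $v$ has positive definite Hessian
and tends to infinity at $\partial\Omega$. Hence
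$\nabla v=|\nabla v|n$ is a diffeomorphism of $\Omega$ onto $\R^2$.
Each level set of $\theta$ is the preimage of a ray, so it is a single
arc issuing from $x_0$. The arc ends at $x_b(\theta)$, because $n$
extends continuously to the outer normal. Along it $v$ increases, so
$u$ decreases. As $u_\tau>0$, the function $\tau$ decreases strictly
from $\tau_0$ to $\tau_b(\theta)$.

The $n$-component of the equation $L(\rho n)=0$ is
$L\rho=-\rho|\nabla\theta|^2$. Therefore (\ref{PI}) yields
\[
Q(\rho z)=\int\rho^2\big(|\nabla z|^2-|\nabla\theta|^2z^2\big)\,dx .
\]
Since $|\nabla z|^2=|\nabla\theta|^2(z_\theta^2+\rho^4z_\tau^2)$ and
$d\theta\,d\tau=\rho^2|\nabla\theta|^2dx$, we obtain (\ref{Qhod}).\epf

{\bf B. Construction of a supersolution.}\ \ From now on in this
section, $\lambda>0$. For $\tau>0$ let $\mu(\tau)$ be the positive
root of $F(\mu)=\tau$. It increases with $\tau$, and $\mu(\tau_0)=M$.
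For $0\leq s\leq\mu(\tau)$ we put
\[
r(s,\tau)=\sqrt{2(\tau-F(s))},\qquad\mbox{so that}\quad
r_s=-\frac fr,\quad r_\tau=\frac1r,\quad r(u,\tau)=\rho .
\]
This is the slope of the one-dimensional solution with energy $\tau$.
Define
\[
\kappa(\tau)=\int_0^{\mu(\tau)}\frac{s^{p+1}}{r}\,ds\Big/
\int_0^{\mu(\tau)}\frac{s^2}{r}\,ds .
\]

\begin{lemma}\label{kappa}
The function $\kappa$ is increasing, and $\kappa>\lambda$.
\end{lemma}
\pf Integration by parts gives
$\int_0^\mu sf/r\,ds=\int_0^\mu r\,ds>0$, which means that
$\kappa>\lambda$. Substituting $s=\mu y$, we find
\[
r^2=\mu^{p+1}(1-y^2)(\psi(y)-\epsilon),\qquad
\psi(y)=\frac{1-y^{p+1}}{m(1-y^2)},\qquad \epsilon=\lambda\mu^{1-p}.
\]
Thus $\kappa/\mu^{p-1}$ is the mean of $y^{p-1}$ on $(0,1)$ for the
weight $y^2(1-y^2)^{-1/2}(\psi-\epsilon)^{-1/2}$. The function $\psi$
is increasing, because $y^{p+1}$ is a convex function of $y^2$. If
$\epsilon_2<\epsilon_1$, the second weight divided by the first is
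$((\psi-\epsilon_1)/(\psi-\epsilon_2))^{1/2}$, which increases with
$y$. By Chebyshev's inequality the mean increases as $\epsilon$
decreases, that is, as $\tau$ increases. The factor $\mu^{p-1}$
increases as well.\epf

We tune the parameters to the solution by setting
\[
\kappa_0=\kappa(\tau_0),\qquad c_1=\frac{c_0}{\kappa_0-\lambda}>0,
\qquad \gamma=\frac1{p+1}-c_1,\qquad \beta=\frac12+\gamma .
\]
With this choice,
\begin{equation}\label{w}
w(s):=F(s)-\gamma sf(s)=c_1s^2(s^{p-1}-\kappa_0).
\end{equation}
For the moment we regard $u$ and $\tau$ as independent variables, with
$\rho=r(u,\tau)$ and $d$ given by (\ref{d}). Define
\begin{equation}\label{g}
g(u,\tau)=\int_0^u\Big(\frac\tau r-\beta r\Big)ds
=-\gamma u\rho+\int_0^u\frac wr\,ds .
\end{equation}
The two expressions agree, since both vanish at $u=0$ and both have
$u$-derivative $(F(u)-\gamma\rho^2)/\rho$. Subscripts on $g$ always
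denote partial derivatives in the variables $(u,\tau)$.

\begin{lemma}\label{ineq}
We have $0<\beta<1$ and $g(M,\tau_0)=0$. For $0<\tau\leq\tau_0$ and
$0<u<\mu(\tau)$,
\begin{equation}\label{two}
E:=g+\rho^4g_{\tau\tau}<0\qquad\mbox{and}\qquad
g_{\tau\tau}\leq\frac{\tau u}{d\,\rho^3}.
\end{equation}
\end{lemma}
\pf Let $I(u)=\int_0^uw/r\,ds$. By (\ref{w}) and Lemma \ref{kappa},
\begin{equation}\label{top}
I(\mu(\tau))\leq0\quad\mbox{for }\tau\leq\tau_0,
\quad\mbox{with equality for }\tau=\tau_0 .
\end{equation}
Hence $g(M,\tau_0)=0$. The first expression in (\ref{g}) then shows
that $\beta>0$. Also $\beta<\frac12+\frac1{p+1}<1$.

The second expression in (\ref{g}) gives
\begin{equation}\label{gtt}
g_{\tau\tau}=\frac{\gamma u}{\rho^3}+3\int_0^u\frac{w}{r^5}\,ds,
\qquad
\frac{E}{\rho^4}=\frac{I(u)}{\rho^4}+3\int_0^u\frac w{r^5}\,ds .
\end{equation}
Let $u_1=\kappa_0^{1/(p-1)}$. Since $w<0$ on $(0,u_1)$, we have $E<0$
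for $u\leq u_1$. Suppose that $u_1<\mu(\tau)$. On $[u_1,\mu(\tau)]$ we
have $f>0$, because $\kappa_0>\lambda$, and
\[
\partial_u\Big(\frac E{\rho^4}\Big)
=\frac{4f}{\rho^6}\Big(I+\frac{\rho w}{f}\Big),\qquad
\partial_u\Big(I+\frac{\rho w}f\Big)=\rho\Big(\frac wf\Big)' .
\]
On this interval
\[
\frac wf=c_1u\,\frac{u^{p-1}-\kappa_0}{u^{p-1}-\lambda}
\]
is a product of nonnegative increasing functions. So $I+\rho w/f$
increases to its final value $I(\mu(\tau))$, and is nonpositive by
(\ref{top}). Therefore $E/\rho^4$ is nonincreasing on
$[u_1,\mu(\tau))$, and it stays negative.

For the second inequality, note that
$g_{\tau\tau}=\int_0^u(3\tau r^{-5}-(2-\beta)r^{-3})\,ds$ increases
with $\beta$. The identities (\ref{g}) and (\ref{gtt}) hold for every
$\gamma=\beta-\frac12$, with $w=F-\gamma sf$. Raising $\gamma$ to
$1/(p+1)$, for which $w=-c_0s^2$, we get
\[
g_{\tau\tau}\leq\frac{u}{(p+1)\rho^3}-3c_0\int_0^u\frac{s^2}{r^5}\,ds .
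\]
The function $d(s)=(p+1)(\tau+c_0s^2)=mr^2+sf(s)$ is positive and
increasing, and $m>1$. Hence
\[
\partial_s\Big(\frac{s^3}{d(s)\,r^3}\Big)
\leq\frac{3s^2(r^2+sf)}{d(s)\,r^5}\leq\frac{3s^2}{r^5}.
\]
It follows that
\[
g_{\tau\tau}\leq\frac{u}{(p+1)\rho^3}-\frac{c_0u^3}{d\,\rho^3}
=\frac{\tau u}{d\,\rho^3},
\]
as claimed.\epf

We return to the solution $u$. Its stress tensor
$\nabla u\otimes\nabla u+(F(u)-\rho^2/2)\,\mathrm{Id}$ is divergence
free. The rows of the cofactor matrix are therefore gradients, and
there is a map $Y:\overline\Omega\to\R^2$ with
\begin{equation}\label{Y}
DY=\tau\,\mathrm{Id}-\nabla u\otimes\nabla u .
\end{equation}
Along $\partial\Omega$ we have $dY=\tau_b\,t\,ds$, where $s$ is arc
length. So $Y(\partial\Omega)$ is a closed, positively curved curve
whose tangent turns once. It bounds a convex body $K$ with nonempty
interior. The support functions of $\Omega$ and $K$ are
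$h_\Omega=n\cdot x_b$ and $h_K=n\cdot Y(x_b)$. Put
$V=(1-\beta)\tau x+\beta Y$ and
\[
\Sigma(\theta,\tau)=
\begin{cases}
n\cdot V+g(u,\tau),&\tau_b(\theta)\leq\tau<\tau_0,\\
(1-\beta)\tau h_\Omega(\theta)+\beta h_K(\theta),
&0\leq\tau\leq\tau_b(\theta).
\end{cases}
\]

\begin{lemma}\label{super}
In $\mathcal O$ the function $\Sigma$ is smooth, and
\begin{equation}\label{Seq}
\Sigma_{\theta\theta}+\Sigma+\rho^4\Sigma_{\tau\tau}=E<0,\qquad
\Sigma_{\tau\tau}=g_{\tau\tau}-\frac{\tau k}{\rho^3N}<0 .
\end{equation}
It is continuous, and concave in $\tau$ on $[0,\tau_0)$. For
$0<\tau<\tau_0$ the compact convex set
\[
C_\tau=\{\xi\in\R^2:\ \xi\cdot n(\theta)\leq\Sigma(\theta,\tau)
\mbox{ for all }\theta\}
\]
has nonempty interior.
\end{lemma}
\pf By (\ref{Y}) and (\ref{der}),
\[
n\cdot dV=(1-\beta)(n\cdot x)\,d\tau+(\tau-\beta\rho^2)\,n\cdot dx
=(1-\beta)(n\cdot x)\,d\tau-g_u\,du .
\]
Consequently
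\[
\Sigma_\theta=t\cdot V,\qquad \Sigma_\tau=(1-\beta)\,n\cdot x+g_\tau .
\]
We have $t\cdot V_\theta=\tau\,t\cdot x_\theta=\tau\rho u_\tau$ and
$g_{u\tau}=(1-\beta)/\rho-\tau/\rho^3$. A second differentiation gives
\[
\Sigma_{\theta\theta}+\Sigma=\tau\rho u_\tau+g,\qquad
\Sigma_{\tau\tau}=g_{\tau\tau}-\frac{\tau u_\tau}{\rho^3}.
\]
Now (\ref{Seq}) follows from (\ref{conc}), (\ref{der}) and
(\ref{two}).

Since $g=g_\tau=0$ for $u=0$, both $\Sigma$ and $\Sigma_\tau$ are
continuous across $\tau=\tau_b(\theta)$. Hence $\Sigma$ is concave in
$\tau$. Since $g(M,\tau_0)=0$, we have $\Sigma\to n\cdot V(x_0)$ as
$\tau\to\tau_0$. Concavity gives
\[
\Sigma(\theta,\tau)\geq\frac{\tau}{\tau_0}\,n\cdot V(x_0)
+\Big(1-\frac\tau{\tau_0}\Big)\beta h_K(\theta).
\]
So $C_\tau$ contains a translate of $(1-\tau/\tau_0)\beta K$.\epf

{\bf C. A Picone identity for the second eigenvalue.}\ \ To keep track
of the strict inequality $E<0$, we introduce the weight
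\begin{equation}\label{omega}
\omega=\min\Big\{1,\ \frac{E}{\rho^4g_{\tau\tau}-\tau\rho k/N}\Big\}.
\end{equation}
It is positive and continuous on $\Omega\setminus\{x_0\}$. For
$\chi\in C_c(\Omega\setminus\{x_0\})$ with $0\leq\chi\leq1$, let
\[
R_\chi(\varphi)=\int_\Omega\chi\,\omega\,\rho^2
\Big(\nabla\frac\varphi\rho\cdot\frac{\nabla\tau}{|\nabla\tau|}\Big)^2dx
=\iint_{\mathcal O}\chi\,\omega\,\rho^4z_\tau^2\,d\theta\,d\tau .
\]
This is a continuous quadratic form on $H^1_0(\Omega)$.

\begin{proposition}\label{picone}
There is no two-dimensional subspace of $H^1_0(\Omega)$ on which
$Q-R_\chi$ is negative definite.
\end{proposition}
\pf Suppose that $W$ is such a subspace. A point has zero capacity, so
we may assume that $W\subset C_c^\infty(\Omega\setminus\{x_0\})$. We
identify $\varphi\in W$ with $z=\varphi/\rho$, extended by zero
outside $\mathcal O$. All these functions are supported in one compact
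set $S\subset\mathcal O$. Put $q=(1-\omega)\rho^4\geq0$. By
(\ref{Qhod}),
\begin{equation}\label{neg}
\iint\big(qz_\tau^2+z_\theta^2-z^2\big)\,d\theta\,d\tau<0
\qquad\mbox{for all }z\in W\setminus\{0\}.
\end{equation}
By (\ref{Seq}) and (\ref{omega}),
\begin{equation}\label{Sq}
\Sigma_{\theta\theta}+\Sigma\leq-q\,\Sigma_{\tau\tau}
\quad\mbox{in }\mathcal O .
\end{equation}

(a) \emph{We replace $\Sigma$ by a smooth family of support
functions.} Let $\hat h(\cdot,\tau)$ be the support function of
$C_\tau$. Then $\hat h\leq\Sigma$. The set
$\{(\xi,\tau):\xi\in C_\tau\}$ is convex by Lemma \ref{super}, so
$\hat h$ is concave in $\tau$. Thus $\hat h_{\theta\theta}+\hat h$ and
$-\hat h_{\tau\tau}$ are nonnegative measures. Let
$T=\{\hat h=\Sigma\}$ be the contact set.

For fixed $\tau$, the measure $\hat h_{\theta\theta}+\hat h$ is the
length measure of the Wulff shape $C_\tau$, and is concentrated on $T$
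\cite[Section 7.5]{schneider}. At a point of $T\cap\mathcal O$, the
symmetric second differences of $\hat h$ in either variable are at
most those of the smooth function $\Sigma$. In the variable $\theta$,
this shows that the measure has finite upper density at each such
point. It is therefore absolutely continuous in $\mathcal O$, with
density at most $(\Sigma_{\theta\theta}+\Sigma)\mathbf 1_T$. In the
variable $\tau$, it shows that the absolutely continuous part of
$-\hat h_{\tau\tau}$ has density at least
$-\Sigma_{\tau\tau}\mathbf 1_T$. By (\ref{Sq}),
\[
\hat h_{\theta\theta}+\hat h\leq-q\,\hat h_{\tau\tau}
\quad\mbox{as measures in }\mathcal O .
\]

Fix a compact interval $J\subset(0,\tau_0)$ whose interior contains
the $\tau$-projection of $S$. For small $\epsilon$, let $h$ be the
convolution of $\hat h$ with a nonnegative mollifier of radius
$\epsilon$ in $(\theta,\tau)$. For $\tau\in J$, the function
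$h(\cdot,\tau)$ is the support function of a convex body with nonempty
interior. Write $\varrho=h_{\theta\theta}+h$, and let $q_\epsilon$ be
the maximum of $q$ over the closed disc of radius $\epsilon$ about a
point. Then
\begin{equation}\label{hq}
\varrho\geq0\ \mbox{ and }\ h_{\tau\tau}\leq0\ \mbox{ for }\tau\in J,
\qquad \varrho\leq q_\epsilon|h_{\tau\tau}|\ \mbox{ on }S .
\end{equation}

(b) \emph{The identity.} For functions of $\theta$ let
\[
\A(\eta,\zeta)=\int_0^{2\pi}(\eta\zeta-\eta_\theta\zeta_\theta)\,d\theta,
\qquad \A(\eta)=\A(\eta,\eta).
\]
Fourier expansion shows that $\A$ has exactly one positive direction.
Also $\A(h)$ is twice the area of the body supported by $h$, so
$A(\tau):=\A(h)^{1/2}>0$. Therefore
\begin{equation}\label{mink}
\A(\eta,h)=0\quad\Longrightarrow\quad\A(\eta)\leq0 .
\end{equation}
Since $\dim W=2$, there is a $z\in W$ of unit norm with
$\int_J\A(z,h)A^{-1}d\tau=0$. Then
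\[
c(\tau)=\frac1{A(\tau)}\int_{\min J}^{\tau}\frac{\A(z,h)}{A}\,d\tau'
\]
vanishes near both ends of $J$. We have
$\A((ch)_\tau,h)=A\,(cA)'=\A(z,h)$, so (\ref{mink}) applies to
$\eta=z-(ch)_\tau$. Integration by parts gives
\begin{align*}
\int_J\A(z,(ch)_\tau)\,d\tau&=-\iint c\varrho z_\tau\,d\theta\,d\tau,\\
\int_J\A((ch)_\tau)\,d\tau&=\int_J(c'A)^2d\tau
-\iint c^2\varrho\,h_{\tau\tau}\,d\theta\,d\tau .
\end{align*}
Expanding $\A(\eta)$, we arrive at the identity
\begin{align*}
\iint\big(q_\epsilon z_\tau^2+z_\theta^2-z^2\big)\,d\theta\,d\tau
={}&\int_J\big((c'A)^2-\A(\eta)\big)\,d\tau\\
&+\iint\big(q_\epsilon z_\tau^2+2c\varrho z_\tau
+c^2\varrho|h_{\tau\tau}|\big)\,d\theta\,d\tau .
\end{align*}
The first term on the right is nonnegative by (\ref{mink}). The last
integrand is nonnegative on $S$, where
$\varrho^2\leq q_\epsilon\varrho|h_{\tau\tau}|$ by (\ref{hq}). It is
nonnegative outside $S$ as well, since $z_\tau=0$ there. As
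$q_\epsilon\to q$ uniformly on $S$, this contradicts (\ref{neg}) for
small $\epsilon$.\epf

\begin{corollary}\label{nondeg}
The solution $u$ has Morse index one, and $\ker L=\{0\}$.
\end{corollary}
\pf Since $Q(u)<0$, Proposition \ref{picone} with $\chi=0$ gives the
index. Let $\varphi\in\ker L$. Then $Q(s_1u+s_2\varphi)=s_1^2Q(u)$. If
$R_\chi(\varphi)>0$ for some $\chi$, the form $Q-R_\chi$ is negative
definite on the span of $u$ and $\varphi$, which is impossible. Hence
$z=\varphi/\rho$ is locally a function of $\theta$ alone. As
$\operatorname{div}(\rho^2\nabla\theta)=0$,
\[
0=L(\rho z)=-\rho|\nabla\theta|^2(z_{\theta\theta}+z).
\]
Thus $\varphi=e\cdot\nabla u$ for a constant vector $e$, first locally
and then in $\Omega$ by analyticity. By Hopf's lemma, $e$ is tangent
to $\partial\Omega$ almost everywhere. So $e=0$.\epf

\section{The Global Branch of Positive Solutions}
We first check that power concavity is neither gained nor lost along a
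continuous family of solutions.

\begin{lemma}\label{clopen}
Assume $\Hc$. Consider the triples $(\lambda,s,u)$, where
$\lambda\geq0$, $s\in[0,1]$ and $u$ solves (\ref{P}) on $\Omega_s$.
Those with $u$ power concave form an open and closed subset, in the
$C^2$ topology.
\end{lemma}
\pf The function
\[
u^{-1}\det\mathbf H=u\det D^2u-m\,(\operatorname{cof}D^2u)(\nabla u,\nabla u)
\]
is continuous on the closed domain. On the boundary it equals
$m\rho^3$ times the curvature, so it is positive there. At a maximum
point $\mathbf H\geq0$. Hence $u$ is power concave exactly when this
function is positive on the closed domain, which is an open condition.

Let $u$ be a limit of power concave solutions. Then $v=u^{-(p-1)/2}$
is convex. Also $\tau\geq0$ by Lemma \ref{coord}. By (\ref{d}),
$d>0$ in the domain: use the last expression if $\lambda>0$, and the
preceding one if $\lambda=0$. So $\Delta v>0$, and
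\[
\Delta v=\frac{\Gamma-\frac{p-1}2\lambda v^2}{v},\qquad
\Gamma=\frac{p+1}{p-1}|\nabla v|^2+\frac{p-1}{2}.
\]
For fixed $\Gamma$, the reciprocal of the right side is convex in
$v>0$ as long as it is positive. By Theorem \ref{rank}, $D^2v$ has
constant rank. The rank is two near the boundary, hence
everywhere.\epf

{\bf A. The smooth domain case.}\ \ Under $\Hs$, the domain is
invariant under a finite dihedral group $G$ containing at least two
reflections. (If the two given reflections generate an infinite group,
then $\Omega$ is a disc, and we choose two orthogonal axes.) By
Theorem \ref{sym} all solutions are $G$-invariant and attain their
maximum at the origin, after a translation in the case of the strip.
The next lemma needs no smoothness of the boundary.

\begin{lemma}\label{nodal}
Assume $\Hs$, and let $\zeta\not\equiv0$ be a $G$-invariant solution
of $L\zeta=0$ in $\Omega$. Suppose that either
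$\zeta\in H^1_0(\Omega)$, or $\Omega$ is bounded and
$\zeta\in C(\overline\Omega)$ has no zero on $\partial\Omega$. Then
$\zeta(0)\neq0$, and $\zeta$ does not change sign outside some compact
subset of $\Omega$.
\end{lemma}
\pf Let $\Omega'$ be the part of $\Omega$ in the closed sector between
two adjacent half-axes $\ell_1$, $\ell_2$ of $G$. Its angle is at most
$\pi/2$. We claim that every component $D$ of
$\{\zeta\neq0\}\cap\Omega'$ meets both $\ell_1$ and $\ell_2$.

In the second case of the lemma, this is clear for the component
adjacent to $\partial\Omega$. Let $D$ be any other component, in
either case, and suppose that it misses $\ell_1$. The union
$\tilde D$ of $D$ and its reflection in $\ell_2$ lies in one of the
two halves $\Omega^+$ into which the axis containing $\ell_1$ divides
$\Omega$. We have $\zeta\mathbf 1_{\tilde D}\in H^1_0(\Omega^+)$ and
$Q(\zeta\mathbf 1_{\tilde D})=0$. By Theorem \ref{sym}, a derivative
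$e\cdot\nabla u$ normal to that axis is a positive solution in
$\Omega^+$. By (\ref{PI}), $\zeta$ is a nonzero multiple of
$e\cdot\nabla u$ in $\tilde D$, hence in $\Omega$. This is impossible,
since one function is even and the other is odd. The claim follows.

Every component therefore contains an arc which joins $\ell_1$ to
$\ell_2$ and avoids the origin. Arcs in different components are
disjoint, hence nested. If $\zeta(0)=0$, then by the strong maximum
principle and analyticity, a positive and a negative component both
have the origin in their closure. But the inner of their two arcs
separates the other component from the origin. So $\zeta(0)\neq0$.

The last assertion needs proof only if $\zeta\in H^1_0(\Omega)$. Each
component then gives a function on which $Q$ vanishes, and these
functions have disjoint supports. So there are finitely many
components, and the outermost arc encloses all of them except its
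own.\epf

\begin{proposition}\label{all}
Assume both $\Hs$ and $\Hc$, and let $\lambda\geq0$. Then every
solution of (\ref{P}) is power concave.
\end{proposition}
\pf Let $\mathcal S$ be the set of all triples $(\lambda,s,u)$ as in
Lemma \ref{clopen}, and define
\[
\pi(\lambda,s,u)=(a,s),\qquad a=\lambda\,u(0)^{1-p}.
\]
We have $a<1$, since otherwise $u$ would be subharmonic. Let
$a_*=\|U_*\|_\infty^{1-p}\in(0,1)$.

(a) \emph{The map $\pi$ is a local homeomorphism into
$[0,\infty)\times[0,1]$.} We apply the implicit function theorem, in
$G$-invariant functions, to (\ref{P}) together with the equation
$\lambda=a\,u(0)^{p-1}$. The unknown is $(\lambda,u)$, and the
linearization is Fredholm of index zero. An element $(\delta,\psi)$ of
its kernel satisfies
\[
L\psi+\delta u=0,\qquad \delta=(p-1)\lambda\nu,\qquad
\mbox{where }\ \nu=\psi(0)/u(0).
\]
By (\ref{Lid}), the function
$\zeta=\psi-\nu\big(u+\frac{p-1}2\,x\cdot\nabla u\big)$ solves
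$L\zeta=0$, and $\zeta(0)=0$. If $\nu\neq0$, then $\zeta$ has no zero
on the boundary, contrary to Lemma \ref{nodal}. So $\nu=\delta=0$, and
the same lemma gives $\psi=0$.

(b) \emph{The map $\pi$ is proper over $\{a\neq a_*\}$.} Take a
sequence in $\mathcal S$ with $a_j\to a$, and put $M_j=u_j(0)$. If
$M_j$ is bounded, so is $\lambda_j$, and $(\mathcal C)$ applies.
Suppose that $M_j\to\infty$. Along a subsequence,
$M_j^{-1}u_j(M_j^{-(p-1)/2}x)$ converges locally to a solution of
\[
-\Delta U+aU=U^p\ \mbox{ in }\R^2,\qquad 0<U\leq U(0)=1 .
\]
Positive superharmonic functions in $\R^2$ are constant, so $a>0$. By
Theorem \ref{sym} and (\ref{PI}), the quadratic form of $U$ is
nonnegative on test functions supported on one side of an axis of $G$.

Let $|y_i|\to\infty$. Along a subsequence, the distance from $y_i$ to
one of the axes tends to infinity, and $U(\cdot+y_i)$ converges
locally to a bounded solution $\tilde U\geq0$. The quadratic form of
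$\tilde U$ is nonnegative on all of $C_c^\infty(\R^2)$. Testing it
with $\tilde U\eta$ gives
\[
(p-1)\int\tilde U^{p+1}\eta^2\,dx\leq\int\tilde U^2|\nabla\eta|^2dx .
\]
Logarithmic cut-off functions $\eta$ show that $\tilde U=0$. Thus $U$
tends to zero at infinity, and Theorem \ref{kw} gives $a=a_*$.

(c) \emph{The set $\mathcal S$ is connected.} By (a) and (b), $\pi$ is
a finite covering over each of the sets $[0,a_*)\times[0,1]$ and
$(a_*,\infty)\times[0,1]$. Over the second set the fibres are empty,
because $a<1$. Since $\pi$ is open, the value $a_*$ is not taken
either. The fibre over $(0,0)$ consists of the solutions of
$-\Delta u=u^p$ in $B_1$. By radial symmetry and scaling there is
exactly one. So $\mathcal S$ is homeomorphic to
$[0,a_*)\times[0,1]$.

(d) By Lemma \ref{clopen}, it remains to show that this radial
solution is power concave. With $R=|x|$ we have $k=\rho/R$ and $b=0$.
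By (\ref{frame}), we need $j(R):=Rd-u\rho>0$. This holds for small
$R$, since $\rho\sim f(u(0))R/2$. Using $d=(p+1)\tau$,
$\tau'=-\rho^2/R$ and $\rho'=f-\rho/R$, we find at any zero of $j$
that
\[
j'=2d-p\rho^2-uf=\rho^2+uf>0 .
\]
So $j$ has no first zero.\epf

\noindent{\bf Proof of Theorem \ref{main2}:}\ Consider the triples
$(\lambda,s,u)$ with $\lambda>0$ and $u$ a power concave solution on
$\Omega_s$, and project them to $(\lambda,s)$. By Corollary
\ref{nondeg}, the implicit function theorem and Lemma \ref{clopen},
the projection is a local homeomorphism into $(0,\infty)\times[0,1]$.
By $(\mathcal C)$ and Lemma \ref{clopen} it is proper. Hence all its
fibres have the same number of points. For $s=0$ this number is one,
by Theorem \ref{kw} and Proposition \ref{all}. The implicit function
theorem shows that $\lambda\mapsto u_\lambda$ is of class $C^1$. The
branch is connected, and by Lemma \ref{clopen} it is open and closed
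in the set of all solutions.\epf

Theorem \ref{main2} and Proposition \ref{all} prove Theorem
\ref{main1} for domains which also satisfy $\Hc$.\vspace{.2cm}

{\bf B. The nonsmooth and the unbounded domain case.}\ \ Assume $\Hs$
only, and let $\lambda>0$. We exhaust $\Omega$ by an increasing
sequence of $G$-invariant domains $\Omega^j$ satisfying $\Hc$. They
are obtained by smoothing the support functions of $G$-invariant
compact convex subsets of $\Omega$ and adding a small constant. We
must show that \emph{every} solution on $\Omega$, even a possibly
degenerate one, is a limit of points on the approximating branches.

\begin{lemma}\label{approx}
Let $u$ be a $G$-invariant solution of (\ref{P}). For large $j$ there
are solutions $u_j$ on $\Omega^j$, with parameters $\lambda_j$, such
that $\lambda_j\to\lambda$ and $u_j\to u$ in $H^1_0(\Omega)$ and in
$C^2_{loc}(\Omega)$. If $\ker L$ contains no nonzero $G$-invariant
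function, we can take $\lambda_j=\lambda$.
\end{lemma}
\pf Let $X$ be the space of $G$-invariant functions in
$H^1_0(\Omega)$, with the scalar product
$(\eta,\zeta)=\int(\nabla\eta\cdot\nabla\zeta+\lambda\eta\zeta)\,dx$.
By Lemma \ref{nodal}, evaluation at the origin is injective on
$X\cap\ker L$. So this space has dimension at most one.

Suppose that it is spanned by $\varphi\neq0$. By (\ref{Lid}) we have
$\int u^p\varphi\,dx=0$. Green's formula for $\varphi\in H^2$ and
$x\cdot\nabla u\in H^1$ then gives
\begin{equation}\label{trans}
-2\lambda\int_\Omega u\varphi\,dx
=\int_{\partial\Omega}(x\cdot n)\,\partial_nu\,\partial_n\varphi\,ds\neq0 .
\end{equation}
Indeed $x\cdot n>0$. By Lemma \ref{nodal} and Hopf's lemma, each of
the two normal derivatives has one strict sign almost everywhere.

Define a $C^1$ map $\mathbf K:\R\times X\to X$ by
\[
(\mathbf K(\lambda',\eta),\zeta)
=\int_\Omega\big(\eta_+^p-(\lambda'-\lambda)\eta\big)\zeta\,dx .
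\]
Let $P_j$ be the orthogonal projection of $X$ onto
$X\cap H^1_0(\Omega^j)$. These projections converge strongly to the
identity. A nonzero solution of $\eta=P_j\mathbf K(\lambda',\eta)$
solves (\ref{P}) on $\Omega^j$ with parameter $\lambda'$. We add one
scalar equation: $\lambda'=\lambda$ if $X\cap\ker L=\{0\}$, and
$(\eta-u,\varphi)=0$ otherwise.

With the identity in place of $P_j$, this system is solved by
$(\lambda,u)$, and its derivative there is invertible. In the second
case this follows from (\ref{trans}). The operator
$D\mathbf K(\lambda,u)$ is compact, also in the strip, where $u$ tends
to zero at infinity. Hence
$P_jD\mathbf K(\lambda,u)\to D\mathbf K(\lambda,u)$ in norm. The maps
$P_jD\mathbf K$ are equicontinuous at $(\lambda,u)$, and the residuals
$u-P_ju$ tend to zero. The contraction mapping principle now gives
solutions $(\lambda_j,u_j)\to(\lambda,u)$ in $\R\times X$. Interior
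estimates give convergence in $C^2_{loc}$.\epf

\noindent{\bf Proof of Theorem \ref{main1}:}\ Let $u$ be any solution,
translated so as to be $G$-invariant, and let $u_j$ be given by Lemma
\ref{approx}. The $u_j$ are power concave by Proposition \ref{all}. In
the limit, $v=u^{-(p-1)/2}$ is convex and
$0\leq\tau\leq\tau_0=F(u(0))$. As in Lemma \ref{clopen}, $D^2v$ has
constant rank. The sublevel sets of $v$ are compact, so
$\nabla v(\Omega)$ contains a neighbourhood of zero. Hence the rank is
two, and $u$ is power concave.

In particular (\ref{conc}) holds, and $\nabla\tau\neq0$ in
$\Omega\setminus\{0\}$. Thus $0<\tau<\tau_0$ there. By Lemma
\ref{ineq}, formula (\ref{omega}) defines a positive continuous weight
$\omega$ for $u$. It is the locally uniform limit, in
$\Omega\setminus\{0\}$, of the weights of the $u_j$.

If $Q-R_\chi$ were negative definite on a two-dimensional subspace, we
could take this subspace in $C_c^\infty(\Omega\setminus\{0\})$. The
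corresponding form for $u_j$ would be negative definite on it for
large $j$, contrary to Proposition \ref{picone}. So that proposition
holds for $u$, and the proof of Corollary \ref{nondeg} applies. It
shows that $u$ has Morse index one, and that every element of $\ker L$
has the form $e\cdot\nabla u$, with $e$ tangent to $\partial\Omega$
almost everywhere. If $\Omega$ is bounded, then $e=0$. In the strip,
$e$ is parallel to the $x_1$-axis, and $\partial_{x_1}u$ does belong
to $\ker L$.

In both cases $\ker L$ contains no nonzero $G$-invariant function. By
the last assertion of Lemma \ref{approx}, $u$ is the limit of
solutions on $\Omega^j$ with the same parameter $\lambda$. These
solutions are unique, by part A. Hence $u$ is unique.\epf

\section{Convergence to Equilibrium, in the Case of a Bounded Domain}
\noindent{\bf Proof of Corollary \ref{conv}:}\ The functional
\[
\mathcal J(\phi)=\int_\Omega\Big(\frac12|\nabla\phi|^2-F(\phi)\Big)dx
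\]
satisfies $\frac{d}{dt}\mathcal J(\phi(t))=-\|\partial_t\phi\|_{L^2}^2$
along solutions of (\ref{par}). By parabolic smoothing, the orbit
$\{\phi(t):t\geq1\}$ of a bounded solution is precompact in
$H^1_0(\Omega)$. By the invariance principle \cite{hale}, its
$\omega$-limit set is a nonempty connected set of nonnegative
equilibria. By the strong maximum principle and Theorem \ref{main1},
there are exactly two such equilibria. So the limit set is one of
them.\epf

\begin{remark}
(What remains open)\ We do not prove the conjecture for convex domains
with fewer than two axes of symmetry. Under $\Hc$, Theorem \ref{main2}
shows that it is equivalent to the power concavity of all solutions,
and that a counterexample cannot be reached from the branch
$u_\lambda$ through a turning or bifurcation point. The range
$-\lambda_1(\Omega)<\lambda<0$ is not covered either. There $c_0<0$,
and the proofs of Lemmas \ref{ineq} and \ref{clopen} do not apply.
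\end{remark}

\begin{thebibliography}{99}
\bibitem{acp} N. Ackermann, M. Clapp and F. Pacella, \emph{Alternating
sign multibump solutions of nonlinear elliptic equations in expanding
tubular domains}, Comm. Partial Differential Equations \textbf{38}
(2013).
\bibitem{bcdt} D. Bartolucci, P. Cosentino, R. Dutta and P.-D. Thizy,
\emph{Uniqueness of positive solutions of the planar Lane--Emden
equation on bounded convex domains}, arXiv:2612.01713.
\bibitem{bn90} H. Berestycki and L. Nirenberg, \emph{Some qualitative
properties of solutions of semilinear elliptic equations in
cylindrical domains}, in: Analysis, et cetera, Academic Press, 1990.
\bibitem{bn91} H. Berestycki and L. Nirenberg, \emph{On the method of
moving planes and the sliding method}, Bol. Soc. Brasil. Mat.
\textbf{22} (1991).
\bibitem{cf} L. A. Caffarelli and A. Friedman, \emph{Convexity of
solutions of semilinear elliptic equations}, Duke Math. J. \textbf{52}
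(1985).
\bibitem{clpzz} H.-G. Chen, P. Luo, S. Peng, F. Zhong and Y. Zhou,
\emph{Uniqueness of positive solutions of the Lane--Emden equation in
smooth convex planar domains}, arXiv:2611.39692.
\bibitem{dgp} L. Damascelli, M. Grossi and F. Pacella,
\emph{Qualitative properties of positive solutions of semilinear
elliptic equations in symmetric domains via the maximum principle},
Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{16} (1999).
\bibitem{dan88} E. N. Dancer, \emph{The effect of domain shape on the
number of positive solutions of certain nonlinear equations},
J. Differential Equations \textbf{74} (1988).
\bibitem{dan03} E. N. Dancer, \emph{Real analyticity and
non-degeneracy}, Math. Ann. \textbf{325} (2003).
\bibitem{gms} M. Gallo, S. Mosconi and M. Squassina, \emph{Power law
convergence and concavity for the logarithmic Schr\"odinger equation},
arXiv preprint, 2024.
\bibitem{gnn} B. Gidas, W.-M. Ni and L. Nirenberg, \emph{Symmetry and
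related properties via the maximum principle}, Comm. Math. Phys.
\textbf{68} (1979).
\bibitem{gn2placeholder-none}\label{none}
\end{thebibliography}
\end{document}
```

The last entry of the bibliography above is a placeholder. Replace that line with the following remaining references.

```latex
\bibitem{gnn2} B. Gidas, W.-M. Ni and L. Nirenberg, \emph{Symmetry of
positive solutions of nonlinear elliptic equations in $\R^n$}, Adv.
Math. Suppl. Stud. \textbf{7A} (1981).
\bibitem{gs} B. Gidas and J. Spruck, \emph{A priori bounds for
positive solutions of nonlinear elliptic equations}, Comm. Partial
Differential Equations \textbf{6} (1981).
\bibitem{grisvard} P. Grisvard, \emph{Elliptic Problems in Nonsmooth
Domains}, Pitman, 1985.
\bibitem{hale} J. K. Hale, \emph{Asymptotic Behavior of Dissipative
Systems}, Amer. Math. Soc., 1988.
\bibitem{hk} M. Holzmann and H. Kielh\"ofer, \emph{Uniqueness of
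global positive solution branches of nonlinear elliptic problems},
Math. Ann. \textbf{300} (1994).
\bibitem{kz} N. I. Karachalios and N. B. Zographopoulos, \emph{On the
dynamics of a degenerate parabolic equation: global bifurcation of
stationary states and convergence}, Calc. Var. Partial Differential
Equations \textbf{25} (2006).
\bibitem{kl} N. J. Korevaar and J. L. Lewis, \emph{Convex solutions of
certain elliptic equations have constant rank Hessians}, Arch.
Rational Mech. Anal. \textbf{97} (1987).
\bibitem{kwong} M. K. Kwong, \emph{Uniqueness of positive solutions of
$\Delta u-u+u^p=0$ in $\R^n$}, Arch. Rational Mech. Anal.
\textbf{105} (1989).
\bibitem{lin} C.-S. Lin, \emph{Uniqueness of least energy solutions to
a semilinear elliptic equation in $\R^2$}, Manuscripta Math.
\textbf{84} (1994).
\bibitem{mppr} P. J. McKenna, F. Pacella, M. Plum and D. Roth, \emph{A
uniqueness result for a semilinear elliptic problem: a
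computer-assisted proof}, J. Differential Equations \textbf{247}
(2009).
\bibitem{mppr2} P. J. McKenna, F. Pacella, M. Plum and D. Roth,
\emph{A computer-assisted uniqueness proof for a semilinear elliptic
boundary value problem}, in: Inequalities and Applications 2010,
Birkh\"auser, 2012.
\bibitem{schneider} R. Schneider, \emph{Convex Bodies: the
Brunn--Minkowski Theory}, 2nd ed., Cambridge Univ. Press, 2014.
\bibitem{svh} Y. Shenfeld and R. van Handel, \emph{Mixed volumes and
the Bochner method}, Proc. Amer. Math. Soc. \textbf{147} (2019).
\bibitem{sperb} R. P. Sperb, \emph{Maximum Principles and Their
Applications}, Academic Press, 1981.
\bibitem{sulem} C. Sulem and P.-L. Sulem, \emph{The Nonlinear
Schr\"odinger Equation}, Springer, 1999.
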